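# Multi-objective discounted games are undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** Can a player in a finite two-player graph game meet several discounted-sum thresholds at once? We show that this question is undecidable under both of its standard readings.

If the thresholds must hold on every play, three objectives suffice, for every fixed rational discount factor λ that is not the reciprocal of an integer. The remaining factors are known to give a decidable problem, so this is a complete dichotomy in λ.

If strategies are randomised and the thresholds must hold in expectation, four objectives suffice, for every rational λ.

It follows that stochastic games with a conjunction of reachability objectives are undecidable, as are one-dimensional discounted-sum games with imperfect information.

## 1. Introduction

### The problems

An *arena* is a finite directed graph with an initial vertex. Every vertex has an outgoing edge and belongs to one of two players, Eve and Adam. The owner of the current vertex chooses the next edge, and both players see the whole history.

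Each edge e has a weight w(e) ∈ ℚ^d. For a fixed rational λ ∈ (0,1), the payoff of a play is

$$\mathrm{DS}(e_0e_1\cdots)=\sum_{i\ge0}\lambda^i w(e_i).$$

All edges and all coordinates use the same λ. We allow parallel edges and rational weights for convenience. They can be removed by storing the last edge in the vertex and by scaling.

Given an arena and a threshold ν ∈ ℚ^d, we consider two problems. Vectors are compared coordinate by coordinate.

- **Sure problem.** Does Eve have a deterministic strategy under which every play has DS ≥ ν? The *strict* version asks for > in every coordinate.
- **Expectation problem.** Does Eve have a randomised strategy under which 𝔼[DS] ≥ ν against every strategy of Adam?

### Previous results

Bruyère, Hautem and Raskin [1] solved games that combine several ω-regular measures. Their first open direction was to add mean-payoff, energy and discounted sum. Conjunctions of mean-payoff objectives are decidable, as are conjunctions of energy objectives [2]. Conjunctions of total-payoff objectives [3] and Boolean combinations of mean-payoff objectives [4] are undecidable. For discounted sum, even plain conjunctions have been unresolved.

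**The sure problem** is decidable for d = 1 [5]. It is decidable for every d when 1/λ is an integer, because each constraint is then ω-regular [6].

The multi-objective problem on graphs was studied by Chatterjee, Forejt and Wojtczak [7]. Hunter and Raskin [8] studied games with interval objectives and left exact targets open. Already for d = 2, the problem contains the open target discounted-sum problem of Boker, Henzinger and Otop [9]. Bertrand, Ghorpade, Rajasekaran, Rubin and Vardi [10] recently solved games with one exact target under finite-memory strategies. Undecidability is known for a different model: containment of automata whose discount factor varies with the transition [11].

**The expectation problem** has mostly been studied for stochastic games, where discounting reduces to reachability. Chen, Forejt, Kwiatkowska, Simaitis and Wiltsche [12] proved undecidability for stochastic games when Eve is restricted to deterministic strategies. For general strategies they proved PSPACE-hardness and left decidability open.

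Brenguier and Forejt [13] obtained decidability results for two objectives. Ashok, Chatterjee, Křetínský, Weininger and Winkler [14] showed that the Pareto frontier can be approximated for any number of reachability objectives. Exact decidability remained open.

### New results

**Theorem 1.** Fix d ≥ 3 and a rational λ ∈ (0,1) such that 1/λ is not an integer.

- (a) The sure problem is Π⁰₁-complete. So is the problem of deciding, in dimension two, whether Eve can force DS = (0,0).
- (b) The strict sure problem is Σ⁰₁-complete.
- (c) If Eve must use a finite-memory strategy, both the strict and the non-strict sure problem are Σ⁰₁-complete.

Thus, for d ≥ 3, the sure problem is decidable **if and only if** 1/λ is an integer. This also answers the discounted-sum part of the question in [1]. Arbitrarily many λ-discounted constraints can be added to the ω-regular objectives of that paper without losing decidability exactly when 1/λ is an integer.

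**Theorem 2.** Fix d ≥ 4 and any rational λ ∈ (0,1). The expectation problem is Π⁰₁-complete.

The arenas in Theorem 2 have no random vertices. The theorem settles the problem left open in [12, 14].

**Corollary 3.** The following problem is undecidable. The input is a finite turn-based stochastic game with rational probabilities, four absorbing states F₁,…,F₄, and rationals ν₁,…,ν₄. The question is whether Eve has a randomised strategy that, against every strategy of Adam, reaches each Fᵢ with probability at least νᵢ. This holds even for games in which absorption has probability one under all strategies.

The next consequence is the discounted counterpart of a theorem of Degorre et al. [15] on mean-payoff games.

**Corollary 4.** If λ ∈ (0,1) is rational and 1/λ is not an integer, the sure problem with one weight function and imperfect information for Eve is undecidable, for both strict and non-strict thresholds.

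### Methods

Both proofs reduce from the halting problem for deterministic two-counter machines started with zero counters, which is Σ⁰₁-complete [16].

For Theorem 1, the key fact is that a non-integer 1/λ lets a player make a discounted sum extremely small without making it zero. How small it can be is determined exactly by the number of steps available. This lets the game compare the lengths of two adjacent time intervals, up to an irrational ratio and a bounded error. An identity for weighted means turns four such comparisons into an exact equality test.

The growth of denominators that we use appears in [9]. The digit algorithm in Lemma 5 is a signed-digit form of rational-base numeration [17]. Letting one player challenge the other's simulation is standard, as in [3, 4].

For Theorem 2, we show that convex hulls and intersections in ℝ³ can rescale the two axes of a planar convex set independently. We then place machine configurations on a parabola, where none is a mixture of others. Monniaux [18] uses parabolas for this purpose in his work on polyhedral invariants.

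Sections 3 and 4 are independent of each other.

## 2. Upper bounds

Let W bound the absolute values of all weights, and put εₙ = λⁿW/(1−λ). Let DSₙ be the sum of the first n terms of DS.

A strategy guarantees DS ≥ ν, surely or in expectation, if and only if for every n it guarantees DSₙ ≥ ν − εₙ in the same sense. These conditions define a decreasing sequence of closed subsets of the compact space of strategies. So a winning strategy exists if and only if every one of these sets is nonempty.

For a given n, nonemptiness is decidable: by finite search in the sure case, and by the first-order theory of the reals in the expectation case. Both problems are therefore in Π⁰₁. Forcing DS = (0,0) is the special case with weights (w₁, w₂, −w₁−w₂) and threshold 0.

Suppose a strategy wins the strict sure problem. Its plays form a compact set and DS is continuous, so it wins with a uniform positive margin. Hence, for some n, it guarantees DSₙ > ν + εₙ, after which Eve may play arbitrarily. The strict problem is therefore in Σ⁰₁, and finite memory always suffices for it.

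Finally, a given finite-memory strategy can be checked by computing, for each coordinate, the minimum discounted sum in a finite graph. So the non-strict finite-memory problem is also in Σ⁰₁.

## 3. The sure problem

Write λ = q₀/p₀ in lowest terms. By assumption, 2 ≤ q₀ < p₀. Define

$$\theta=1-\frac{\log q_0}{\log p_0}\in(0,1),\qquad M(s,u)=(1-\theta)s+\theta u .$$

For integers s < t < u, the *error* of the triple (s,t,u) is

$$\operatorname{err}(s,t,u)=t-M(s,u).$$

### 3.1 Registers

We will group the edges of a play into blocks of length k, to be chosen later. Put p = p₀ᵏ, q = q₀ᵏ and β = p/q = λ⁻ᵏ. Then β = p^θ for every k. We will have β ≥ 2.

A *digit* is a number e/q with e an integer and |e| ≤ p. A *register* starts at 0 and is updated by r ← βr + ξ, where ξ is a digit. A digit sequence is *legal* if its first digit is not an integer. For n ≥ 1, put

$$\Lambda_n=\{\,j/q^n : j\in\mathbb Z,\ q\nmid j\,\}.$$

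These sets are pairwise disjoint and do not contain 0.

**Lemma 5.**

1. After a legal sequence of n digits, the register lies in Λₙ.
2. Every r ∈ Λₙ ∩ [−1,1] is produced by a legal sequence of n digits that keeps the register in [−1,1] throughout.

*Proof.* Both claims are immediate for n = 1.

For (1), the digit e/q takes j/qⁿ to (pj + eqⁿ)/qⁿ⁺¹. The new numerator is congruent to pj modulo q, and p is coprime to q.

For (2), let r = j/qⁿ with n ≥ 2. Choose an integer e with |e| ≤ p/2 and eqⁿ⁻¹ ≡ j (mod p). Then

$$r'=\frac{r-e/q}{\beta}=\frac{j'}{q^{n-1}},\qquad\text{where } j'=\frac{j-eq^{n-1}}p\in\mathbb Z .$$

Since pj′ ≡ j (mod q), we have r′ ∈ Λₙ₋₁. Also |r′| ≤ 1/β + 1/2 ≤ 1. Produce r′ by induction and append the digit e/q. ∎

Suppose a register is 0 at time s. It receives a legal sequence at times s+1,…,t and the digit 0 at times t+1,…,u. By Lemma 5, its least possible absolute value at time u is exactly

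$$\beta^{\,u-t}q^{-(t-s)}=\beta^{\,u-s}p^{-(t-s)}=p^{-\operatorname{err}(s,t,u)}. \tag{1}$$

If the error is nonnegative, this value can be attained while keeping the register in [−1,1] throughout.

### 3.2 Encoding a computation by triples

A *specification* consists of:

- a finite alphabet Γ with an end letter ⊣;
- a regular language L whose words end in ⊣ and contain no other ⊣;
- finitely many *tests*, each a triple (S,T,U) of subsets of Γ.

An *instance* of the test (S,T,U) in a word α₁⋯αₘ is a triple of positions s < t < u such that:

- αₛ ∈ S;
- t is the first position after s with a letter in T;
- u is the first position after t with a letter in U.

We require that, in every word of L, each position with a letter in S begins an instance of that test.

**Lemma 6.** From a two-counter machine one can compute a specification, independent of k, with the following properties.

1. If the machine halts, some word of L has all its instances with error in [0,2].
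2. If it does not halt, every word of L has an instance whose error exceeds 3 in absolute value.

*Proof.* By inserting idle steps, we may assume that the machine addresses its two counters alternately. Each rule has a source state, a target state, a guard "= 0" or "> 0", and an increment δ ∈ {−1,0,1}. The guard and the increment concern the addressed counter.

The machine halts if and only if there are rules ρ₀,…,ρ_{h−1} and natural numbers n₀,…,n_{h+1} such that:

- (i) the rules form a path from the initial state to the halting state, n₀ = n₁ = 0, and nᵢ satisfies the guard of ρᵢ for all i < h;
- (ii) nᵢ₊₂ = nᵢ + δᵢ for all i < h, where δᵢ is the increment of ρᵢ.

The language will enforce (i), and the tests will enforce (ii).

*The language.* Fix an integer K > 9/(θ(1−θ)), depending only on λ. A letter other than ⊣ is a possibly empty set of marks. A word of L is built from any data satisfying (i), as follows.

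It has separator marks at positions 1 = P₀ < ⋯ < P_{h+2}, where

$$P_{i+1}-P_i=K(n_i+2).$$

The letter ⊣ directly follows the last separator. For i < h, position Pᵢ is also marked with ρᵢ.

For each i < h, put

$$a=P_i,\qquad b=P_{i+1}+K\delta_i,\qquad a'=P_{i+2},\qquad b'=P_{i+3}.$$

Then a < b < a′ < b′, and consecutive gaps are at least K. These four positions carry marks A, B, A′, B′. Three more marks E, E′, G are placed at arbitrary positions e, e′, g subject to

$$a<e<b,\qquad a'<e'<b',\qquad e<g<e'. \tag{2}$$

All seven marks have colour i mod 4. There are no other marks. Intervals [Pᵢ, Pᵢ₊₃] of the same colour are disjoint.

This language is effectively regular. An automaton measures each gap modulo K and compares it with 2K. It remembers the last four rules and the last K letters. For each colour, it records which of the seven marks have occurred in the current interval.

*The tests.* Identify a mark with the set of letters containing it. For each colour, take the tests (A,E,B), (A′,E′,B′), (A,G,B′) and (E,G,E′). Their instances are exactly the triples

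$$(a,e,b),\qquad(a',e',b'),\qquad(a,g,b'),\qquad(e,g,e'),$$

for each i < h. Expanding the definition of M gives

$$M\big(M(a,b),M(a',b')\big)-M(a,b')=\theta(1-\theta)\big((b-a)-(b'-a')\big). \tag{3}$$

By construction, (b−a) − (b′−a′) = K(nᵢ + δᵢ − nᵢ₊₂).

*Proof of 1.* Take data satisfying (i) and (ii), so that both sides of (3) vanish. Choose

$$e=\lceil M(a,b)\rceil,\qquad e'=\lceil M(a',b')\rceil,\qquad g=\lceil M(a,b')\rceil+1 .$$

By (3), we have 0 ≤ M(e,e′) − M(a,b′) < 1. Hence all four errors lie in [0,2].

Whenever u − s ≥ K, we have s < M(s,u) and M(s,u) + 2 < u. This gives the first two conditions of (2). It then gives the third, because e′ − e > a′ − b ≥ K.

*Proof of 2.* Suppose all errors in some word of L have absolute value at most 3. By the first two instances, M(e,e′) is within 3 of M(M(a,b),M(a′,b′)). By the last two, it is within 6 of M(a,b′). So (3) yields

$$\theta(1-\theta)K\,|n_i+\delta_i-n_{i+2}|\le 9 .$$

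By the choice of K, the integer nᵢ + δᵢ − nᵢ₊₂ is zero. Thus (ii) holds and the machine halts. ∎

### 3.3 A game with two registers

Fix the specification of Lemma 6. Now choose k ≥ 6 so that β ≥ 8|Γ| + 1. Give the letters distinct codes c(α) ∈ {0,4,…,4(|Γ|−1)}. Each −c(α) is a digit.

The game is played by Prover (he) and Refuter (she) on two registers x and y. Each round updates both registers once. Prover is the *keeper* of x. Until a test begins, y has no keeper and receives the digit 0.

An *audit* of a register r at scale ε ends the game. The keeper wins if |r| ≤ ε. The other player wins if |r| ≥ 2ε. Otherwise nobody wins.

After every round, **before anything else happens**, Refuter may audit x at scale 1. If she does not, and y has a keeper, the keeper's opponent may audit y at scale 1.

There are three phases.

1. **Commit.** Prover plays a legal sequence on x, one digit per round. After any round he may move to phase 2.

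2. **Recite.** In each round Prover announces a letter α, and x receives the digit −c(α).
   - If α = ⊣, the game ends. Prover wins if the announced word is in L, and Refuter wins otherwise.
   - If α ≠ ⊣, Refuter may start a test (S,T,U) with α ∈ S. She names either player as keeper of y, and phase 3 begins.

3. **Test.** Prover keeps announcing letters, and x is updated as in phase 2.
   - The keeper of y plays a legal sequence on y, up to and including the first round of this phase whose letter is in T.
   - From then on, y receives the digit 0.
   - After the first later round whose letter is in U, the register y is audited. The scale is 1 if its keeper is Prover, and p⁻³ if its keeper is Refuter.

The purpose of x is to fix the whole word before Refuter chooses a test.

**Lemma 7.** If the machine halts, Prover has a strategy under which every play is finite and won by him. Otherwise, Refuter has a strategy under which every finite play is won by her. In both cases the strategy keeps |x| and |y| at most 3β.

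*Proof.* Each strategy below audits any register kept by the opponent as soon as its absolute value is at least 2. It also keeps the player's own registers in [−1,1]. So every round begins with |x|, |y| < 2. Digits have absolute value at most β, which gives the bound 3β.

*Suppose the machine halts.* Let α₁⋯αₘ be the word from Lemma 6(1). For 0 ≤ i ≤ m, put

$$\tau_i=\sum_{j=i+1}^{m}c(\alpha_j)\beta^{\,i-j}.$$

Then 0 ≤ τᵢ ≤ 4|Γ|/(β−1) ≤ 1/2.

Choose N with βᵐq⁻ᴺ ≤ 1/2. Of two consecutive integers, at least one is not divisible by q. So there is x* ∈ Λ_N with |x* − τ₀| ≤ q⁻ᴺ. Prover commits to x* using Lemma 5, and then recites the word. After i letters,

$$x=\tau_i+\beta^i(x^*-\tau_0)\in[-1,1].$$

He therefore wins every audit of x, and he wins if no test is started.

If a test is started, it follows an instance (s,t,u) of his word, with error in [0,2]. If he keeps y, then by (1) he can hold it in [−1,1] to the end. If Refuter keeps y, then by (1) its final absolute value is at least p⁻² ≥ 2p⁻³. He wins in both cases.

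*Suppose the machine does not halt.* Let x* be the value of x when phase 2 begins, if it ever does. Call a word *sound* if reciting it from x* keeps |x| < 2 after every letter.

Distinct codes differ by at least 4. So each sound word has at most one sound extension by a letter. Refuter wins by an audit as soon as the recited word is not sound.

If no sound word belongs to L, she never starts a test, and she wins every finite play.

Otherwise, let α ∈ L be sound. Prover must follow α or lose an audit immediately. By Lemma 6(2), α has an instance (s,t,u) whose error is below −3 or above 3. Refuter starts the corresponding test at position s.

- If the error is below −3, she names Prover as keeper. By (1), |y| ≥ 2 at position u at the latest, so she wins.
- If the error is above 3, she names herself and plays the digits that attain (1). Then |y| ≤ 1 throughout, and |y| ≤ p⁻³ at position u.

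In the second case, Prover gains nothing by departing from α. The rule for the digit of y in a round depends only on earlier letters. So in the round of his first departure y is still as planned, and Refuter then audits x before anything else happens. ∎

### 3.4 From registers to discounted sums

We need one gadget. *For every nonempty finite union Z of compact rational boxes in ℝ², there is an arena controlled by Eve whose set of discounted sums is exactly Z.*

To obtain the interval [0,1], choose an integer m ≥ 1 with (1−λ)/m ≤ λ. Use one vertex with loops of weight j(1−λ)/m for j = 0,…,m. The intervals j(1−λ)/m + λ[0,1] have union [0,1]. Iterating this equality shows that the discounted sums are exactly the points of [0,1]. Affine changes of the weights and products give all boxes. An initial choice, with the boxes rescaled by 1/λ, gives finite unions.

Now let Eve take either role in the register game, and let Adam take the other. The available moves depend only on finite control information, never on the register values. So the moves form a finite arena.

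Between two register updates there are at most five choices: two audit decisions, one change of phase, and two digits. Represent them by a block of exactly k edges, padding with forced moves. All weights in the block are zero except the last. The last is λ(ξ,η), where ξ and η are the digits given to x and y. After n rounds, the accumulated discounted sum is

$$\beta^{-n}(x_n,y_n), \tag{4}$$

where xₙ and yₙ are the register values.

For each type of ending, let Z be the set of register values in [−3β,3β]² for which Eve wins that ending. If this set is empty, take Z = {(4β,4β)} instead. When the game ends after round n, complete block n+1 with zero weights and enter the gadget for −βZ. The total payoff is then

$$\mathrm{DS}=\beta^{-n}\big((x_n,y_n)-z\big),\qquad z\in Z\text{ chosen by Eve}. \tag{5}$$

Provided the registers lie in [−3β,3β]², the following hold.

- If Eve won the ending, she can choose z = (xₙ,yₙ).
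- If Adam won it, then ‖(xₙ,yₙ) − z‖_∞ ≥ p⁻³ for every z ∈ Z.

**Proof of Theorem 1.** The upper bounds are in Section 2. For hardness it suffices to take d = 3, since coordinates can be duplicated.

(a) Let Eve be Refuter. Suppose the machine does not halt, and let her follow Lemma 7. If the register game ends, she obtains DS = (0,0) by (5). If it never ends, the registers stay bounded, so DS = (0,0) by (4).

If the machine halts, Adam forces an ending that he wins, and then DS ≠ (0,0).

So Eve can force (0,0) exactly when the machine does not halt. With the third weight −w₁−w₂ added, this objective becomes DS ≥ (0,0,0).

(b) Let Eve be Prover, and again add the third weight −w₁−w₂. Put γ = p⁻³/4, and add λβγ(1,1,1) to the last edge before each final gadget. Writing (u₁,u₂) = (xₙ,yₙ) − z, an ending now gives

$$\mathrm{DS}=\beta^{-n}\,(u_1+\gamma,\ u_2+\gamma,\ -u_1-u_2+\gamma).$$

If the machine halts, Eve forces an ending with u₁ = u₂ = 0. Every coordinate is then positive.

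If it does not halt, let Adam follow Lemma 7. A play in which the register game never ends has DS = 0. A play in which it ends has a negative coordinate. Indeed, three nonnegative coordinates would give |u₁|, |u₂| ≤ 2γ < p⁻³. So Eve wins the strict problem exactly when the machine halts.

(c) Use the arena from (b). If the machine halts, Eve wins the strict problem with finite memory by Section 2. She then also wins the non-strict one.

Suppose the machine does not halt, but some finite-memory strategy σ guarantees DS ≥ 0. By the argument in (b), the register game never ends when σ plays against Adam's strategy from Lemma 7. The product of the arena with the memory of σ is finite. So σ is also consistent with an ultimately periodic play in which the register game never ends.

On this play the three coordinates are nonnegative and sum to zero, so DS = 0. By (4), −xₙ is then the first coordinate of the discounted sum of the suffix after round n. An ultimately periodic play has finitely many suffixes, so xₙ takes finitely many values.

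But the digit sequence of x is legal, so xₙ ∈ Λₙ for every n. These sets are pairwise disjoint, a contradiction. ∎

**Proof of Corollary 4.** Take a three-dimensional arena without parallel edges, with threshold 0. Make three copies, where copy i uses only the weight wᵢ. Adam first chooses a copy by an edge of weight 0. Eve observes the vertex of the original arena, but neither the copy nor the weights.

Her observation-based strategies are exactly her strategies in the original arena. Such a strategy wins if and only if it meets the threshold in each of the three coordinates. Apply Theorem 1. ∎

## 4. The expectation problem

In this section λ ∈ (0,1) is any rational number.

### 4.1 Exactly achievable expectations

For a vertex v, let Val(v) be the set of vectors z for which Eve has a randomised strategy from v with 𝔼[DS] = z against *every* strategy of Adam.

For a family B of sets indexed by vertices, define

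$$\Phi(B)(v)=\begin{cases}\operatorname{conv}\displaystyle\bigcup_{e:v\to v'}\big(w(e)+\lambda B(v')\big)&\text{if Eve owns }v,\\[3mm] \displaystyle\bigcap_{e:v\to v'}\big(w(e)+\lambda B(v')\big)&\text{if Adam owns }v.\end{cases}$$

The next lemma is the exact-payoff form of a standard fixed-point argument; compare [12, 19].

**Lemma 8.** The sets Val(v) are bounded and convex, and Val = Φ(Val). Every family B of bounded sets with B ⊆ Φ(B) satisfies B ⊆ Val.

*Proof.* Boundedness is clear. We first show Val ⊆ Φ(Val). Let σ achieve z from v.

If Adam owns v, then after each edge e the continuation of σ achieves (z − w(e))/λ.

If Eve owns v, consider an edge e that σ plays with positive probability. Adam can change his behaviour after e without changing it after any other first edge. The total expectation is always z, so the continuation after e has an expectation z_e that does not depend on his strategy. Thus z is a convex combination of the points w(e) + λz_e, as required.

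Now suppose that B is bounded and B ⊆ Φ(B). Replacing each set by its convex hull preserves these properties, so assume the sets are convex. Starting from z₀ ∈ B(v), Eve maintains a promise zₙ in the set B of the current vertex.

- At Adam's vertices, after the edge e, the new promise is (zₙ − w(e))/λ.
- At her own vertices, she writes zₙ as a convex combination of points w(e) + λz_e, with z_e in the set B of the target of e. By convexity, one point per edge suffices. She plays e with the corresponding probability and promises z_e.

Against every strategy of Adam, 𝔼[DSₙ + λⁿzₙ] = z₀ for all n. The promises are bounded, so 𝔼[DS] = z₀. Hence B ⊆ Val.

Finally, Φ is monotone, so this conclusion applies both to B = conv Val and to B = Φ(Val). This gives convexity and Val = Φ(Val). ∎

### 4.2 Games solve equations between planar convex sets

Let Q = [0,1]², and identify ℝ² with the plane ℝ² × {0} in ℝ³. For rational r > 0, define

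$$S_r(X)=Q\cap\{(rx_1,\ r^2x_2):(x_1,x_2)\in X\}.$$

A *system* is a finite list of equations Xᵢ = φᵢ(X₁,…,Xₙ) whose unknowns are convex subsets of Q. Each φᵢ is built from the unknowns and the constants ∅ and {(1,1)}, using intersection, convex hull of a union, and the maps S_r.

A *subsolution* is a family of convex sets Bᵢ ⊆ Q with Bᵢ ⊆ φᵢ(B₁,…,Bₙ) for all i.

**Lemma 9.** From a system one can compute an arena with weights in ℚ³ and vertices vᵢ such that the sets Val(vᵢ) solve the system and contain every subsolution.

*Proof.* By Lemma 8, a single vertex can compute any of

$$\lambda\operatorname{conv}(Y\cup Z),\qquad\lambda(Y\cap Z),\qquad w+\lambda Y$$

from the sets Y and Z at its successors.

Every rational polytope is available as a constant. Give Eve one edge for each corner, weighted by that corner and leading to a sink with a zero loop. The empty set is the intersection of two distinct points. Call an acyclic composition of these operations and constants a *circuit*.

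*Rescaling one axis.* Fix a rational c > 0. In ℝ³, put

$$o=(c-1,0,1),\qquad o'=(0,0,1),\qquad H=\{z_1=cz_3\},\qquad H'=\{z_3=\tfrac12\}.$$

We claim that every convex X ⊆ [0,1] × ℝ satisfies

$$\operatorname{conv}\Big(\big(\operatorname{conv}(X\cup\{o\})\cap H\big)\cup\{o'\}\Big)\cap H'=\Big\{\big(\tfrac{cx_1}2,\tfrac{x_2}2,\tfrac12\big):x\in X\Big\}. \tag{6}$$

If X is empty, both sides are empty, since o ∉ H and o′ ∉ H′.

Otherwise, conv(X ∪ {o}) is the union of the segments from points of X to o. The point (1−s)(x₁,x₂,0) + s·o lies in H exactly when (1−s)x₁ = s. So the first intersection consists of the points

$$\frac{(cx_1,\ x_2,\ x_1)}{1+x_1},\qquad x\in X.$$

This set is convex, so the second hull is again a union of segments. Give one of these points weight m and give o′ weight 1−m. The third coordinate of the mixture is 1 − m/(1+x₁). It equals 1/2 exactly when m = (1+x₁)/2, which lies in [1/2,1]. The mixture is then (cx₁/2, x₂/2, 1/2). This proves (6).

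When X ranges over subsets of a fixed bounded box, H and H′ can be replaced by sufficiently large rational polygons. Each of the four operations in (6) then takes one vertex and contributes a factor λ. We scale the four constants by 1, λ, λ² and λ³ to match. A fifth vertex translates the result back to height 0. This circuit computes

$$X\longmapsto\{\kappa\,(cx_1,x_2):x\in X\},\qquad\kappa=\lambda^5/2.$$

*Rescaling both axes.* Let X ⊆ Q be convex. After the circuit above, the second coordinate still lies in [0,1]. So we may apply the same construction to the second axis, with a constant c′. The result is the image of X under diag(κ²c, κ²c′).

Since c and c′ are arbitrary, circuits compute every positive rational diagonal map on convex subsets of Q. In particular, they compute multiplication by 1/λ.

*The operations of a system.* For convex X, Y ⊆ Q, the sets λ(X ∩ Y), λ conv(X ∪ Y) and λS_r(X) are now all computable. For the last one, apply diag(r,r²) and then the intersection vertex with the constant Q. All three sets lie in Q, so the factor λ can be removed.

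Hence, for each i, there is a circuit that computes λ⁻¹φᵢ on convex subsets of Q.

*Closing the loops.* Let vᵢ be a vertex of Adam with two edges of weight zero. One leads to the constant λ⁻¹Q. The other leads to the circuit for λ⁻¹φᵢ, whose inputs are the vertices v₁,…,vₙ.

The first edge ensures Val(vᵢ) ⊆ Q, and these sets are convex by Lemma 8. So all circuits receive valid inputs, and the sets Val(vᵢ) solve the system.

Given a subsolution, assign Bᵢ to vᵢ and evaluate the circuits to obtain sets at all other vertices. This gives a bounded family B ⊆ Φ(B). By Lemma 8, Bᵢ ⊆ Val(vᵢ). ∎

### 4.3 Counter machines on a parabola

Write ⟨x⟩ = (x,x²), and let 𝓔 = {z ∈ ℝ² : z₂ ≥ z₁²}. By strict convexity of the square function, each ⟨x⟩ is an extreme point of 𝓔. Therefore

$$Y\subseteq\mathcal E\ \text{ and }\ \langle x\rangle\in\operatorname{conv}Y\quad\Longrightarrow\quad\langle x\rangle\in Y. \tag{7}$$

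Each S_r maps subsets of 𝓔 to subsets of 𝓔. For x ∈ [0,1], we have ⟨x⟩ ∈ S_r(X) if and only if ⟨x/r⟩ ∈ X.

For nonempty R ⊆ {2,3}, let N_R be the set of finite products of numbers 1/r with r ∈ R, including the empty product 1. Introduce an unknown C_R with the equation

$$C_R=\operatorname{conv}\Big(\{\langle1\rangle\}\cup\bigcup_{r\in R}S_{1/r}(C_R)\Big). \tag{8}$$

**Lemma 10.** Every solution C_R ⊆ Q of (8) lies in 𝓔. If x > 0 and ⟨x⟩ ∈ C_R, then x ∈ N_R.

*Proof.* The function f(z) = z₁² − z₂ is convex and vanishes at ⟨1⟩. The map defining S_{1/r} divides f by r². So μ = sup f(C_R) is finite and nonnegative, and (8) gives μ ≤ μ/4. Hence μ = 0 and C_R ⊆ 𝓔.

Let ⟨x⟩ ∈ C_R with x > 0. By (7) and (8), either x = 1, or ⟨rx⟩ ∈ C_R for some r ∈ R. Each use of the second alternative at least doubles x, and C_R ⊆ Q. So repeated application reaches 1, which shows x ∈ N_R. ∎

**Proof of Theorem 2.** Take a two-counter machine and name its counters 2 and 3. Encode the counter values (a,b) by x = 2⁻ᵃ3⁻ᵇ. Write N and C for N_R and C_R with R = {2,3}.

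For x ∈ N, counter r is zero exactly when x ∈ N_{\{5−r\}}. It is positive exactly when rx ∈ N.

To the three equations (8), add an unknown X_ℓ and one equation for each instruction ℓ.

- If ℓ is "halt":

$$X_\ell=\varnothing.$$

- If ℓ is "increment r and go to ℓ′":

$$X_\ell=C\cap S_r(X_{\ell'}).$$

- If ℓ is "if r is zero go to ℓ′, else decrement r and go to ℓ″":

$$X_\ell=C\cap\operatorname{conv}\Big(\big(C_{\{5-r\}}\cap X_{\ell'}\big)\cup S_{1/r}(X_{\ell''})\Big).$$

Consider the solution provided by Lemma 9. Every X_ℓ lies in C, and hence in 𝓔. Let ℓ₀ be the initial instruction. We claim that

$$\langle1\rangle\in X_{\ell_0}\iff\text{the machine does not halt}.$$

For the forward direction, suppose x ∈ N and ⟨x⟩ ∈ X_ℓ. Then ℓ is not the halting instruction. We show that the successor of the configuration (ℓ,x) has the same property.

For an increment, ⟨x/r⟩ ∈ X_{ℓ′}, as required. For a conditional instruction, (7) leaves two cases.

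- If ⟨x⟩ ∈ C_{\{5−r\}} ∩ X_{ℓ′}, then counter r is zero by Lemma 10. The successor is (ℓ′,x).
- If ⟨rx⟩ ∈ X_{ℓ″} ⊆ C, then rx ∈ N by Lemma 10, so counter r is positive. The successor is (ℓ″,rx).

By induction from (ℓ₀,1), the machine never halts.

Conversely, suppose the run is infinite. Assign to C_R the convex hull of {⟨x⟩ : x ∈ N_R}. Assign to X_ℓ the convex hull of the points ⟨x⟩ such that (ℓ,x) occurs in the run.

Each generating point lies in the right-hand side of its equation. For X_ℓ, this holds because the successor configuration also occurs in the run. The right-hand sides are convex, so this assignment is a subsolution. Lemma 9 gives ⟨1⟩ ∈ X_{ℓ₀}, which proves the claim.

Start the arena at the vertex for X_{ℓ₀}. Eve can guarantee 𝔼[DS] = (1,1,0) exactly when the machine does not halt.

Add a fourth weight −w₁−w₂−w₃, and take ν = (1,1,0,−2). The coordinates of every payoff sum to zero, as do those of ν. So 𝔼[DS] ≥ ν is equivalent to 𝔼[DS] = ν. This proves Π⁰₁-hardness for d = 4, and hence for all d ≥ 4. Section 2 gives membership. ∎

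**Proof of Corollary 3.** Take the four-dimensional arena just constructed. The coordinates of each edge weight sum to zero. Choose a rational ε > 0 such that all the numbers πᵢ(e) = 1/4 + εwᵢ(e) are nonnegative. For each edge e, they form a probability vector.

Insert a random vertex into each edge e. It continues along e with probability λ, and moves to the absorbing state Fᵢ with probability (1−λ)πᵢ(e). Absorption then has probability one under all strategies.

Histories before absorption are exactly the histories of the original arena, so strategies in the two games correspond. For every pair of strategies,

$$\Pr(\text{reach }F_i)=\sum_{n\ge0}\lambda^n(1-\lambda)\,\mathbb E[\pi_i(e_n)]=\tfrac14+\varepsilon(1-\lambda)\,\mathbb E[\mathrm{DS}]_i .$$

So the thresholds 1/4 + ε(1−λ)νᵢ are achievable exactly when ν is achievable in the original arena. ∎

Placing the i-th unit weight on the loop at Fᵢ gives the same undecidability result for stochastic games with four expected mean-payoff objectives. Placing it on the edges that enter Fᵢ from other vertices gives the result for four expected total rewards.

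## 5. What remains open

We do not settle the sure problem in dimension two, which contains the target discounted-sum problem [9] and the one-dimensional exact-value games of [8]. We also leave open the expectation problem in dimension three.

The proof of Theorem 1 needs two players who can each write into a register. It therefore does not decide the one-player problem, or the universality of discounted-sum automata [20].

## References

1. V. Bruyère, Q. Hautem, J.-F. Raskin. On the complexity of heterogeneous multidimensional quantitative games. arXiv, 2015; conference version in CONCUR 2016.
2. Y. Velner, K. Chatterjee, L. Doyen, T. A. Henzinger, A. Rabinovich, J.-F. Raskin. The complexity of multi-mean-payoff and multi-energy games. *Information and Computation* 241, 2015.
3. K. Chatterjee, L. Doyen, M. Randour, J.-F. Raskin. Looking at mean-payoff and total-payoff through windows. *Information and Computation* 242, 2015.
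4. Y. Velner. Robust multidimensional mean-payoff games are undecidable. FoSSaCS 2015.
5. U. Zwick, M. Paterson. The complexity of mean payoff games on graphs. *Theoretical Computer Science* 158, 1996.
6. S. Bansal, S. Chaudhuri, M. Y. Vardi. Comparator automata in quantitative verification. *Logical Methods in Computer Science*, 2022.
7. K. Chatterjee, V. Forejt, D. Wojtczak. Multi-objective discounted reward verification in graphs and MDPs. LPAR 2013.
8. P. Hunter, J.-F. Raskin. Quantitative games with interval objectives. FSTTCS 2014.
9. U. Boker, T. A. Henzinger, J. Otop. The target discounted-sum problem. LICS 2015.
10. N. Bertrand, P. Ghorpade, S. Rajasekaran, S. Rubin, M. Y. Vardi. The stochastic target discounted-sum problem. arXiv:2609.03670, 2026.
11. U. Boker, G. Hefetz. Discounted-sum automata with multiple discount factors. *Logical Methods in Computer Science*, 2025.
12. T. Chen, V. Forejt, M. Kwiatkowska, A. Simaitis, C. Wiltsche. On stochastic games with multiple objectives. MFCS 2013.
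13. R. Brenguier, V. Forejt. Decidability results for multi-objective stochastic games. ATVA 2016; arXiv:1605.03811.
14. P. Ashok, K. Chatterjee, J. Křetínský, M. Weininger, T. Winkler. Approximating values of generalized-reachability stochastic games. LICS 2020; arXiv:1908.05106.
15. A. Degorre, L. Doyen, R. Gentilini, J.-F. Raskin, S. Toruńczyk. Energy and mean-payoff games with imperfect information. CSL 2010.
16. M. Minsky. *Computation: Finite and Infinite Machines.* Prentice-Hall, 1967.
17. S. Akiyama, C. Frougny, J. Sakarovitch. Powers of rationals modulo 1 and rational base number systems. *Israel Journal of Mathematics* 168, 2008.
18. D. Monniaux. On the decidability of the existence of polyhedral invariants in transition systems, arXiv:1709.04382; and The existence of polyhedral invariants is undecidable for linear systems, arXiv:2609.31146.
19. D. Abreu, D. Pearce, E. Stacchetti. Toward a theory of discounted repeated games with imperfect monitoring. *Econometrica* 58, 1990.
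20. U. Boker. Discounted-sum automata – reductions between the universality problems. EXPRESS/SOS 2026; arXiv:2612.01332.
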